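\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}

\begin{document}
\allowdisplaybreaks

\title[Limiting absorption for focusing Helmholtz equations]{The limiting absorption
principle for focusing nonlinear Helmholtz equations with large data}
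\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a limiting absorption principle for the focusing nonlinear Helmholtz equation
with any subcritical power, where the nonlinear medium fills the whole space or a
half-space. All solutions of the problem with absorption obey a bound that depends only
on the input power. No smallness or symmetry is assumed. The result is applied to the
construction of bounded solutions with an arbitrary square integrable incoming far field,
in particular for the Kerr equation in $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the nonlinear Helmholtz equation
\begin{equation}\label{eq:NLH}
  -\Delta u-u=N(u):=\Gamma(x)|u|^{q-2}u\quad\text{in }\R^d
\end{equation}
for complex-valued $u$ in the focusing case $\Gamma\geq 0$. The frequency lies inside the
spectrum of the linear part. The usual way to select the physical solutions of such an
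equation is to add a small absorption, that is, to solve
\begin{equation}\label{eq:NLHeps}
  -\Delta u-(1+i\eps)u=N(u)+f\quad\text{in }\R^d
\end{equation}
and to let $\eps\to 0^+$. For linear equations this is classical. Does it work for the
nonlinear equation itself when the data are large? The problem \eqref{eq:NLHeps} has no
variational structure and no maximum principle, so everything depends on a priori bounds.

\medskip

Let us recall what is known. Uniform bounds for the linear resolvent were proved by Agmon
and H\"ormander \cite{AH} and by Perthame and Vega \cite{PV} in spaces of Morrey type, and
by Kenig, Ruiz and Sogge \cite{KRS} and Guti\'errez \cite{Gu} in Lebesgue spaces. Mandel
\cite{Ma}, whose paper is our starting point, extended the Lebesgue space theory to a class
of periodic operators. These linear results have been applied to nonlinear Helmholtz
equations in three ways. The contraction principle gives solutions with a prescribed
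\emph{small} incident wave \cite{Gu,GHSZ}, see also \cite{Ma2}. The dual variational method
of Ev\'equoz and Weth \cite{EW}, which is also used in \cite{Ma}, gives large real-valued
standing waves, but their incident part cannot be prescribed. Finally, Chen, Ev\'equoz and
Weth \cite{CEW} treat large incident waves by degree theory, for certain localized
nonlinearities that are linearly bounded or defocusing. For focusing powers they obtain an
unbounded branch of solutions and point out that it may blow up at a finite amplitude of
the incident wave.

\medskip

The question has a long history in nonlinear optics. For $d=3$ and $q=4$, equation
\eqref{eq:NLH} models a laser beam in a Kerr medium. Its paraxial approximation is the
cubic Schr\"odinger equation in the plane, whose solutions can blow up once the power
exceeds a critical value \cite{Gl}. Whether the Helmholtz equation still has regular
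solutions at such powers is a long-standing problem, see Fibich, Ilan and Tsynkov
\cite{FIT}. Formal and numerical studies \cite{FF,Fi,FIT,BFT} indicate that nonparaxiality
and backscattering arrest the collapse. Sever \cite{Se} obtained solutions on bounded
domains by variational methods, which requires selfadjoint boundary conditions and thus
excludes radiation. We do not know of any earlier a priori bound for large radiating
solutions of the focusing equation in dimension $d\geq2$.

\medskip

Our assumptions are the following.
\begin{itemize}
  \item[(A1)] $d\geq 2$ and $2<q<\frac{2d}{d-2}$ (for $d=2$ this means $2<q<\infty$).
  \item[(A2)] $\Gamma(x)=\Gamma_\pm$ for $\pm x_d>0$, where $\Gamma_+,\Gamma_-\in[0,1]$
  are constants.
\end{itemize}
The value of the frequency and the upper bound for $\Gamma_\pm$ are normalizations. The
case $\Gamma_+=\Gamma_-$ is a bulk medium, and $\Gamma_-=0$ describes a nonlinear
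half-space next to a linear one. We measure solutions in the norm
$$
  \|u\|_{\cM}^2:=\sup_{z\in\R^d,\,R\geq 1}\frac1R\int_{B_R(z)}\big(|u|^2+|\nabla u|^2\big),
$$
which is finite both for spherical waves and for self-trapped beams. The power
$\eps\|u\|_2^2$ absorbed in \eqref{eq:NLHeps} is at most
$$
  P:=\eps^{-1}\|f\|_2^2,
$$
and we call $P$ the input power. Our main result is the following.

\begin{thm}\label{thm:LAP}
Assume (A1),(A2). There are $C,M>0$ depending only on $d,q$ such that for all
$\eps\in(0,1]$ and $f\in L^2(\R^d)$ equation \eqref{eq:NLHeps} has a solution
$u\in H^2(\R^d)$, and every such solution satisfies
\begin{equation}\label{eq:main}
  \|u\|_{\cM}\leq C(1+P)^M.
\end{equation}
If $f$ is bounded, then $\|u\|_\infty$ is bounded in terms of $d,q,P,\|f\|_\infty$. Every
sequence of solutions with $\eps\to0^+$ and bounded $P$ has a subsequence that converges in
$H^1_{loc}(\R^d)$ to a bounded solution of \eqref{eq:NLH} with $\|u\|_\cM<\infty$.
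\end{thm}

So there is no collapse: at any power, the intensity stays bounded as the absorption is
removed. The upper bound for $q$ is optimal. For $q=\frac{2d}{d-2}$, $\Gamma=1$ and
$\eps=1$, a sum of $n$ truncated Aubin--Talenti bubbles with disjoint supports in $B_1(0)$
solves \eqref{eq:NLHeps} with $\|f\|_2\to0$ as the bubbles concentrate, whereas
$\|u\|_\cM^2\geq cn$.

\medskip

We apply Theorem~\ref{thm:LAP} to the scattering problem. Write $\hat x=x/|x|$. An incident
wave with far field $h_-\in L^2(\Sp)$ is generated by the sources
\begin{equation}\label{eq:source}
  f^\eps:=-2i\eps\psi^\eps,\qquad
  \psi^\eps(x):=|x|^{\frac{1-d}2}e^{-i|x|-\eps|x|/2}h_-(\hat x).
\end{equation}
They tend to zero in $L^2(\R^d)$, and $P=4\|h_-\|_2^2$ for all $\eps$.

\begin{thm}\label{thm:scat}
Assume (A1),(A2), $d\geq3$ and $q>\frac{2d}{d-1}$. Let $h_-\in L^2(\Sp)$ be arbitrary and
let $u$ be any limit, as in Theorem~\ref{thm:LAP}, of solutions with the sources
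\eqref{eq:source}. Then $u$ is a bounded solution of \eqref{eq:NLH} with incoming far field
$h_-$ and an outgoing far field $h_+$ satisfying $\|h_+\|_2\leq\|h_-\|_2$, in the sense that
\begin{equation}\label{eq:weak}
  \frac1R\int_0^R e^{\mp ir}r^{\frac{d-1}2}u(r\,\cdot)\,dr\rightharpoonup h_\pm
  \quad\text{in }L^2(\Sp)\text{ as }R\to\infty.
\end{equation}
\end{thm}

A classical radiation condition cannot hold for all solutions with $\|u\|_\cM<\infty$.
Indeed, for $\Gamma=1$ and $\beta>1$ there are the filaments $e^{i\beta x_d}\varphi(x')$,
where $\varphi$ is a ground state of $-\Delta\varphi+(\beta^2-1)\varphi=\varphi^{q-1}$ in
$\R^{d-1}$. We show that the condition holds away from finitely many rays, and from the
interface if there is one, in the range of exponents where the paraxial equation can
collapse. This range includes the Kerr case $d=3$, $q=4$.

\begin{thm}\label{thm:rad}
In the situation of Theorem~\ref{thm:scat} let $q\geq\frac{2(d+1)}{d-1}$. Then there is a
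finite set $\Sigma\subset\Sp$ with the following property. Let $\cC$ be the cone over a
compact subset of $\Sp\setminus\Sigma$, which in the case $\Gamma_+\neq\Gamma_-$ is assumed
not to meet the equator $\{\theta_d=0\}$. Then $u\in L^q(\cC)$ and
\begin{equation}\label{eq:strong}
  \lim_{R\to\infty}\frac1R\int_{\cC\cap B_R}
  \Big|u-|x|^{\frac{1-d}2}\big(e^{-i|x|}h_-(\hat x)+e^{i|x|}h_+(\hat x)\big)\Big|^2dx=0.
\end{equation}
\end{thm}

Let us say what is not proved here. We make no claim of uniqueness. We do not describe $u$
along the rays in $\Sigma$, and in particular we do not exclude that part of the field
travels inwards along them. Bounded nonlinear scatterers and slabs are not covered. The
existence statement in Theorem~\ref{thm:LAP} is proved below with $-\Delta$ replaced by
$-\Delta+V$ for any real $V\in L^\infty(\R^d)$, for instance a periodic one, but the
uniformity in $\eps$ relies on conservation of momentum and remains open in the setting
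of \cite{Ma}.

\medskip

The proof is based on the stress tensor $T$ of a solution, whose divergence is controlled
by the data. If $T$ were positive semidefinite, the Morawetz multipliers of \cite{PV} would
give a Morrey bound. In the focusing case only the trace of $T$ is positive on average.
However, the negative part of $T$ is concentrated where $u$ is not small, and this set is
thin. A divergence-free tensor concentrated on a set of dimension less than two has rank at
most one, and such a matrix is semidefinite. For measures, statements of this kind are due
to Ambrosio and Soner \cite{AS} and to Arroyo-Rabasa, De Philippis, Hirsch and Rindler
\cite{ADHR}. We prove a version at finite scales by a martingale argument in the spirit of
\cite{HS,ASW}. By itself it only gives an error $o(1)$ on each dyadic scale, while the
number of relevant scales tends to infinity as $\eps\to0$. The main new point is that the
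statement improves itself when it is applied in anisotropic coordinates adapted to the
current error. Iteration makes the errors summable and leads to an almost monotonicity
formula. In Theorem~\ref{thm:scat} we identify the far field by testing against free waves,
as Nakanishi \cite{Na} did for the Schr\"odinger equation, and in Theorem~\ref{thm:rad} we
use the first order operators of Yafaev \cite{Ya}.

\medskip

Section~\ref{sec:est} contains the a priori estimates, and Theorems~\ref{thm:LAP}
and~\ref{thm:scat} are derived from them in Section~\ref{sec:proofs}. The proofs of two
propositions are postponed to Sections~\ref{sec:rank} and~\ref{sec:pos}.
Theorem~\ref{thm:rad} is proved in Section~\ref{sec:rad}. The letters $c,C$ stand for
positive constants whose values may vary. Matrices carry the Frobenius norm,
$S(v,v'):=v\cdot Sv'$ and $\jb{x}:=(1+|x|^2)^{1/2}$. We fix a smooth, radial, nonincreasing
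function $\chi$ with $1_{B_1}\leq\chi\leq1_{B_2}$.

\section{Estimates}\label{sec:est}

In this section we assume (A1),(A2). Let $u\in H^2_{loc}(\R^d)$ be any function and set
$$
  g:=-\Delta u-u-N(u).
$$
We assume that the $L^2$-norms of $u,\nabla u,g$ over unit balls are uniformly bounded.
With $\kappa:=\frac12-\frac1q$ we consider
\begin{gather*}
  m=|u|^2,\qquad p=\Gamma|u|^q,\qquad E=|\nabla u|^2+m+p,\qquad D=|\nabla u|^2-m-p,\\
  \phi=|g|(|u|+|\nabla u|),\qquad
  T=\Real(\nabla u\otimes\nabla\bar u)-\big(\tfrac12D+\kappa p\big)I.
\end{gather*}
Since $|u|^q\in W^{1,1}_{loc}$, direct differentiation gives
$$
  \diver T=-\Real(g\nabla\bar u)+\tfrac1q|u|^q\nabla\Gamma,\qquad
  D=\tfrac12\Delta m+\Real(g\bar u).
$$
Here $|u|^q\nabla\Gamma$ is a normal force on the interface. The reflected function
$u^*(x):=u(x',-x_d)$ satisfies the same relations with the reflected $\Gamma$ and $g$, and
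its interface force is the opposite one. \emph{From now on $m,p,E,D,\phi,T$ denote the sums
of the above quantities for $u$ and for $u^*$.} Then we have, in all of $\R^d$,
\begin{equation}\label{eq:T}
  |T|\leq C_0E,\qquad|\diver T|\leq\phi,\qquad|D-\tfrac12\Delta m|\leq\phi
\end{equation}
for some $C_0\geq1$. Assumption (A1) enters through
$$
  c_0:=\frac{1-d\kappa}2>0,\qquad\sigma:=\frac{2q}{q-2}-d>0.
$$
From $\tr T=\frac12(E+D)-\frac d2D-d\kappa p$ and $p\leq\frac12(E-D)$ we obtain
\begin{equation}\label{eq:trace}
  \tr T\geq c_0E+\big(c_0-\tfrac dq\big)D.
\end{equation}
On a cube $Q$ of side length $1/\beta$, Sobolev's inequality reads
\begin{equation}\label{eq:Sob}
  \int_Qp\leq C\beta^{-\sigma(q-2)/2}\Big(\int_Q(E+\beta^2m)\Big)^{q/2}.
\end{equation}

Let $w(x)=ce^{-\jb x}$ with $\int w=1$, let $w_r:=r^{-d}w(\cdot/r)$, and write
$T_r:=w_r*T$, $E_r:=w_r*E$ and so on. We have $w_r(x-y)\leq e^{|y|/r}w_r(x)$ and
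\begin{equation}\label{eq:w}
  |\nabla w_r|\leq\frac{w_r}r,\qquad|\Delta w_r|\leq\frac{Cw_r}{r^2},\qquad
  |w_r*w_\rho-w_r|\leq\frac{C\rho}rw_r\quad(\rho\leq r/2).
\end{equation}
Hence, for all $r>0$,
\begin{equation}\label{eq:moll}
  T_r\geq-(p_r+|D_r|)I,\qquad\tr T_r\geq c_0E_r-C|D_r|,\qquad
  |D_r|\leq Cr^{-2}m_r+\phi_r.
\end{equation}
In particular $\tr T_r\geq\frac{c_0}2E_r-C\phi_r$ if $r$ is large.

\medskip

The following general result on matrix fields will be used at large scales with $k=2$ and
at small scales with $k=1$. It is proved in Section~\ref{sec:rank}.

\begin{prop}\label{prop:rank}
Let $k\in\{1,2\}$, $0<s<k$ and $\delta\in(0,1)$. There is $h_0>0$ such that the following
holds for $0<h\leq h_0$. Let $S$ be a field of symmetric matrices with
$|S|\leq\mu\in L^1(\R^d)$ and $\diver S\in L^1(\R^d)$. Let $H$ be a measurable set whose
intersection with any unit ball can be covered by at most $h^{-s}$ balls of radius $h$.
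Then there are at most countably many disjoint cubes $Q_i$ such that $\int_{Q_i}S$ lies
within distance $\delta\int_{Q_i}\mu$ of a symmetric matrix of rank less than $k$, and
$$
  \int_{H\setminus\bigcup Q_i}\mu\leq\delta\|\mu\|_1+\|\diver S\|_1.
$$
\end{prop}

\subsection{Estimates at large scales}

The central estimate of the paper says that the averaged stress tensor is positive
semidefinite up to an error which is summable over dyadic scales. It is proved in
Section~\ref{sec:pos}.

\begin{prop}\label{prop:pos}
Let $\tau\in(0,1)$ and let $r_0$ be sufficiently large, depending on $d,q,\tau$. If
$\int_{B_r(z)}E\leq r^{3/2}$ for all $z\in\R^d$ and $r\geq r_0$, then
$$
  T_r\geq-\Big(\tau\Big(\frac{\log r_0}{\log r}\Big)^2E_r+r\phi_r\Big)I
  \quad\text{in }\R^d\text{ for all }r\geq r_0.
$$
\end{prop}

It implies an almost monotonicity formula for the density
$$
  \Theta(z,r):=\frac1r\int_{\R^d}E(x)e^{-|x-z|/r}\,dx.
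$$

\begin{prop}\label{prop:mono}
Let $\tau\in(0,1)$ and let $r_0$ be sufficiently large, depending on $d,q,\tau$. If
\begin{equation}\label{eq:growth}
  \int_{B_r(z)}E\leq r^{4/3}\quad\text{for all }z\in\R^d,\ r\geq r_0,
\end{equation}
then we have, for all $z\in\R^d$ and $r_0\leq r\leq L$,
$$
  \Theta(z,r)\leq Cr_0^\tau\Big(\Theta(z,L)+\int_{\R^d}\phi(x)e^{-|x-z|/L}\,dx\Big).
$$
\end{prop}

\begin{proof}
It suffices to prove this for small $\tau$ with $r_0^{C\tau}$ in place of $r_0^\tau$. We
take $z$ as the origin. By \eqref{eq:growth}, the hypothesis of Proposition~\ref{prop:pos}
holds with $r_0^{8/9}$ in place of $r_0$. For $R\geq r_0$ put $\ell:=R^{8/9}$ and
$$
  T^{(R)}:=T_\ell+\Big(\tau\Big(\frac{\log r_0}{\log R}\Big)^2E_\ell+\ell\phi_\ell\Big)I,
  \qquad\eta(R):=\tau\Big(\frac{\log r_0}{\log R}\Big)^2+R^{-1/9}.
$$
Proposition~\ref{prop:pos} and \eqref{eq:moll} give $T^{(R)}\geq0$ and
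$\tr T^{(R)}\geq\frac{c_0}2E_\ell$. If a matrix field $\Phi$ is supported in $B_{2R}$ and
satisfies $|\Phi|\leq R^{-1}$, $|\nabla\Phi|\leq R^{-2}$, then
\begin{equation}\label{eq:Phi}
  w_\ell*|\Phi|\leq CR^{-1}e^{-|x|/R},\qquad
  |w_\ell*\Phi-\Phi|\leq C\ell R^{-2}e^{-|x|/R},
\end{equation}
and therefore
\begin{equation}\label{eq:compare}
  \Big|\int(T-T^{(R)}):\Phi\Big|\leq C\eta(R)\Theta(0,R)+CR^{-1/9}\int\phi\,e^{-|x|/R}.
\end{equation}

Enlarging $r$ by a factor less than two, we may assume $L=2^Jr$. Let $R_j:=2^jr$,
$\chi_0:=\chi(\cdot/r)$ and $\chi_j:=\chi(\cdot/R_j)-\chi(\cdot/R_{j-1})$ for $j\geq1$. Let
$a(x):=(r^2+|x|^2)^{1/2}$. Testing $\diver T$ with $\chi(x/L)\nabla a$ yields
$$
  \sum_{j=0}^J\int T:\chi_j\nabla^2a\leq CY,\qquad
  Y:=\Theta(0,L)+\int\phi\,e^{-|x|/L}.
$$
Up to a constant factor, $\chi_j\nabla^2a$ is admissible in \eqref{eq:compare} with $R=R_j$,
and $\nabla^2a\geq cr^2R_j^{-3}I$ on $\supp\chi_j$. So the positivity of $T^{(R_j)}$, the
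lower bound for its trace and \eqref{eq:Phi} imply
$$
  \int T:\chi_j\nabla^2a\geq cr^2R_j^{-3}\int\chi_jE
  -C\eta(R_j)\Theta(0,R_j)-CR_j^{-1/9}Y.
$$
The function $r^{-1}e^{-|x|/r}$ is bounded by $C\sum_{j\leq J}r^2R_j^{-3}\chi_j$ in $B_L$
and by $L^{-1}e^{-|x|/L}$ outside $B_L$. We sum over $j$ and apply the same argument with
$R_i$ in place of $r$. This gives
$$
  \Theta(0,R_i)\leq CY+C\sum_{j=i}^J\eta(R_j)\Theta(0,R_j)\qquad(0\leq i\leq J).
$$
For small $\tau$ and large $r_0$ the term $j=i$ can be absorbed. Since
$\sum_j\eta(R_j)\leq C\tau\log r_0+C$, the discrete Gronwall inequality yields
$\Theta(0,r)\leq Cr_0^{C\tau}Y$.
\end{proof}

For $u\in H^2(\R^d)$ the hypothesis \eqref{eq:growth} can be removed by descending through
the scales.

\begin{lem}\label{lem:large}
Let $0<\tau<\frac1{12}$, $u\in H^2(\R^d)$ and $K\geq\|g\|_2\|u\|_{H^1}$. If $K$ is
sufficiently large, depending on $d,q,\tau$, then
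$$
  \int_{B_r(z)}E\leq CK^{1+4\tau}r\quad\text{for all }z\in\R^d,\ r\geq K^4.
$$
\end{lem}

\begin{proof}
We have $E\in L^1$ and $\|\phi\|_1\leq CK$. Suppose that \eqref{eq:growth} holds for some
$r_0\geq K^4$. Proposition~\ref{prop:mono} with $L\to\infty$ gives
\begin{equation}\label{eq:descent}
  \int_{B_r(z)}E\leq Cr_0^\tau Kr\quad\text{for all }z\in\R^d,\ r\geq r_0/2.
\end{equation}
The right hand side is at most $Cr_0^{\tau+1/4}r\leq r^{4/3}$ if $K$ is large. So
\eqref{eq:growth} also holds for $r_0/2$. Since it holds for $r_0=2^nK^4$ with $n$ large,
it holds for $r_0=K^4$, and \eqref{eq:descent} is the claim.
\end{proof}

\subsection{Estimates at small scales}

The number $\|g\|_2\|u\|_{H^1}$ measures the input of momentum, whereas the input power
only controls $\|g\|_2\|u\|_2$. To close this gap we show that most of the energy cannot be
carried by very narrow structures.

\begin{prop}\label{prop:apriori}
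There are $C,M>0$ depending only on $d,q$ such that all $u\in H^2(\R^d)$ satisfy
$$
  \|u\|_\cM\leq CF^M,\qquad F:=1+\|g\|_2\big(\|u\|_2+\|g\|_2\big).
$$
\end{prop}

\begin{proof}
Put $K:=\|g\|_2\|u\|_{H^1}$ and $\cE:=\int E$. Fix $\gamma\in(0,1)$ and
$\tau\in(0,\frac1{12})$ with $\gamma(1+\sigma)>1+4\tau$. We show that
$K\leq CF^{1/(1-\gamma)}$. Lemma~\ref{lem:large}, applied with this upper bound in place
of $K$, then proves the result.

Let $\delta>0$ be small. We may assume $K\geq C_1F$, where $C_1\geq1/\delta$ is large
depending on $\delta$. Then $\cE\geq\|u\|_{H^1}^2\geq K^2/F\geq K/\delta$. Set
$$
  \beta:=K^\gamma,\qquad\rho:=1/\beta,\qquad\ell:=\min\{K^4,\delta\cE/K\}\geq1.
$$
The integral of $E$ over any ball of radius $2\ell$ is at most $C_\delta K^{1+4\tau}\ell$.
This is Lemma~\ref{lem:large} if $\ell=K^4$, and otherwise it follows from
$\cE=K\ell/\delta$. Tile $\R^d$ by cubes $Q$ of side length $\rho$ and let $H$ be the union
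of those with $\int_QE>\delta\beta^\sigma$. The number of cubes of $H$ that meet a ball of
radius $\ell$ is at most
$$
  C_\delta K^{1+4\tau}\ell\beta^{-\sigma}=C_\delta K^{-c}\ell\beta,
  \qquad c=\gamma(1+\sigma)-1-4\tau>0.
$$
Put $h:=\sqrt d/(\ell\beta)$. Since $K^\gamma\leq\ell\beta\leq K^5$, for large $K$ the
number $h$ is small and the above count is at most $h^{-s}$ with
$s:=\max\{1-\frac c6,\frac12\}<1$.

After rescaling by $\ell$, Proposition~\ref{prop:rank} applies with $k=1$, $S=T_\rho$ and
$\mu=C_0E_\rho$. It provides disjoint cubes $Q_i$ with
$$
  \Big|\int_{Q_i}T_\rho\Big|\leq C\delta\int_{Q_i}E_\rho,\qquad
  \int_{H\setminus\bigcup Q_i}E_\rho\leq\delta\cE+C\ell K\leq C\delta\cE.
$$
For small $\delta$, the trace inequality in \eqref{eq:moll} gives
$\int_{Q_i}E_\rho\leq C\int_{Q_i}|D_\rho|$. As $H$ is a union of cubes of side length
$\rho$, we conclude
$$
  \int_HE\leq C\int_HE_\rho\leq C\delta\cE+C\|D_\rho\|_1
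  \leq C\delta\cE+C\beta^2\|u\|_2^2.
$$
On each of the remaining cubes $Q$ either $\int_QE\leq\beta^2\int_Qm$ holds, or
\eqref{eq:Sob} gives $\int_Qp\leq C\delta^{(q-2)/2}\int_QE$. Since $p\leq E$ and
$\int D\leq CK\leq C\delta\cE$, we arrive at
$$
  \cE=\int(D+2m+2p)\leq C\big(\delta+\delta^{(q-2)/2}\big)\cE+C\beta^2\|u\|_2^2,
$$
where $C$ does not depend on $\delta$. For small $\delta$ this means
$\|u\|_{H^1}\leq C\beta\|u\|_2$. Multiplying by $\|g\|_2$ we get $K\leq CK^\gamma F$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:LAP} and Theorem~\ref{thm:scat}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:LAP}]
Let $u\in H^2(\R^d)$ solve \eqref{eq:NLHeps}. Testing with $\bar u$ and taking imaginary
parts gives $\eps\|u\|_2\leq\|f\|_2$. So $g=f+i\eps u$ satisfies $\|g\|_2\leq2\|f\|_2$, and
$F\leq1+6P$. Proposition~\ref{prop:apriori} yields \eqref{eq:main}.

In particular, $u$ is bounded in $H^1$ on unit balls. Since $q$ is subcritical, the usual
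elliptic bootstrap gives the bound for $\|u\|_\infty$. Along a sequence with $\eps\to0$ and
bounded $P$ we have $g\to0$ in $L^2$. A subsequence of the solutions converges in
$L^q_{loc}$, and then by the equation in $H^1_{loc}$. The limit solves \eqref{eq:NLH}, has
finite $\cM$-norm and is bounded by the same bootstrap.

It remains to prove existence. Here we allow $-\Delta+V$ in place of $-\Delta$, where
$V\in L^\infty(\R^d)$ is real, and constants may depend on $\eps$ and $V$. For any solution
we still have $\eps\|u\|_2\leq\|f\|_2$, so Proposition~\ref{prop:apriori} bounds
$\|u\|_\cM$ in terms of $\|f\|_2$. Given this bound, the Gagliardo--Nirenberg inequality on
unit cubes implies $\int|u|^q\leq\frac12\|u\|_{H^1}^2+C\|u\|_2^2$. Testing the equation
with $\bar u$ we get
\begin{equation}\label{eq:H1}
  \|u\|_{H^1}\leq C(\|f\|_2),
\end{equation}
uniformly for all $\Gamma$ as in (A2). By the subcritical bootstrap, $H^1$-solutions belong
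to $H^2$, so \eqref{eq:H1} applies to them.

Let first $f\in C_0^\infty(\R^d)$. For small $s>0$ consider
$$
  X:=\jb x^{-s}L^q(\R^d),\qquad\mathcal K(u):=(-\Delta+V-1-i\eps)^{-1}(N(u)+f).
$$
The resolvent maps $\jb x^{-t}H^{-1}$ to $\jb x^{-t}H^1$ for every $t\geq0$, as one sees by
conjugating with $\jb{\delta x}^t$ for small $\delta$. Hence $\mathcal K$ is continuous and
bounded on bounded sets as a map from $X$ to $\jb x^{-s(q-1)}H^1$, and this space is
compactly embedded in $X$. If $u=t\mathcal K(u)$ with $t\in[0,1]$, then $u$ solves the
equation with $t\Gamma$ and $tf$, so \eqref{eq:H1} holds. Testing with
$\min\{\jb x,n\}\bar u$, taking imaginary parts and letting $n\to\infty$ gives
$$
  \eps\int\jb x|u|^2\leq\|u\|_2\|\nabla u\|_2+\|\jb xf\|_2\|u\|_2\leq C.
$$
Interpolation with the bound in $L^{\tilde q}$ for some $\tilde q\in(q,\frac{2d}{d-2})$
shows $\|u\|_X\leq C$ if $s$ is small. Schaefer's fixed point theorem provides a solution.
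For general $f\in L^2$ we approximate $f$ by test functions and pass to a weak limit
using \eqref{eq:H1}.
\end{proof}

To identify the far field of the limit we test against damped spherical waves. For
$b\in C^\infty(\Sp)$ put
$$
  \Psi_b(x):=|x|^{\frac{1-d}2}e^{ik_\eps|x|}b(\hat x),\qquad
  k_\eps:=\sqrt{1+i\eps}=1+\tfrac i2\eps+O(\eps^2).
$$
For a smooth function $Z$ of $r=|x|$ that vanishes near the origin we have
\begin{equation}\label{eq:spherical}
  (-\Delta-k_\eps^2)(Z\Psi_b)=-(2ik_\eps Z'+Z'')\Psi_b-r^{-2}Z\Psi_{\tilde b},
  \qquad\tilde b:=\Delta_{\Sp}b-\tfrac{(d-1)(d-3)}4b.
\end{equation}

\begin{lem}\label{lem:short}
Let $d\geq3$, $q>\frac{2d}{d-1}$, $\xi\in C_0^\infty(0,\infty)$, $b\in C^\infty(\Sp)$ and
$P_0>0$. There are $c,C>0$ such that all solutions $u\in H^2(\R^d)$ of \eqref{eq:NLHeps}
with $\eps\in(0,1]$ and $P\leq P_0$ satisfy
$$
  \Big|\int N(u)\,\xi(|x|/R)\,\Psi_b\Big|\leq CR^{-c}\qquad(R\geq1).
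$$
\end{lem}

\begin{proof}
By Theorem~\ref{thm:LAP} and \eqref{eq:Sob} we have $\int_{B_r(z)}E\leq Cr$ for $r\geq1$.
If $q\leq3$, H\"older's inequality bounds the integral by $CR^{d-q(d-1)/2}$, which proves
the claim. So let $q>3$. On unit cubes we have
\begin{equation}\label{eq:cube}
  \int_Q|u|^{q-1}\leq C\Big(\int_QE\Big)^{\frac{q-3}2}\int_QE.
\end{equation}
This gives the bound $CR^{(3-d)/2}e^{-c\eps R}$, which suffices if $d\geq4$ or
$\eps\geq R^{-7/8}$.

Now let $d=3$, $\eps<R^{-7/8}$ and $R$ large. Call a unit lattice cube \emph{bright} if it
meets the support of $\xi(|x|/R)$ and $\int_QE>R^{-1/20}$. We show that the bright cubes
cover a small solid angle. Put $L:=R^{3/4}$. Since $\|g\|_2\leq C\eps^{1/2}$, we have
$$
  \int\phi\,e^{-|x-z|/L}\leq C(\eps L)^{1/2}\leq CR^{-1/16}\quad\text{for all }z.
$$
Proposition~\ref{prop:mono} applies with some $r_0$ depending only on $P_0$. It shows
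$\Theta(z,L)\geq cR^{-1/20}$ for the center $z$ of every bright cube. On the other hand,
$\sum_i\Theta(z_i,L)\leq CR/L$ for any $L$-separated points $z_i\in B_{CR}$. So the bright
cubes are covered by $CR^{3/10}$ balls of radius $2L$, and their directions by $CR^{3/10}$
caps of radius $CR^{-1/4}$. We can therefore write $b=b_1+b_2$, where $b_2$ vanishes in all
directions of bright cubes and
$$
  \|b_2\|_\infty\leq C,\qquad\|b_1\|_2\leq CR^{-1/10},\qquad\|b_1\|_{C^2}\leq CR^{1/2}.
$$
By \eqref{eq:cube}, the contribution of $b_2$ is at most $CR^{-(q-3)/40}$. For $b_1$ we
insert $N(u)=(-\Delta-k_\eps^2)u-f$ and integrate by parts. By \eqref{eq:spherical} and
$\|\Psi_{b_1}\|_2\leq C\eps^{-1/2}\|b_1\|_2$, its contribution is at most
$C\|b_1\|_2+CR^{-1}\|b_1\|_{C^2}\leq CR^{-1/10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scat}]
Let $u^\eps\to u$ be the given sequence. Take $\zeta\in C_0^\infty(0,1)$ with
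$\int\zeta=1$ and put $Z_R(x):=\int_0^{|x|/R}\zeta$. We apply Lemma~\ref{lem:short} to
each term of $Z_R=\sum_{j\geq0}(Z_{2^jR}-Z_{2^{j+1}R})$. Testing \eqref{eq:NLHeps} with
$Z_R\Psi_b$ and using \eqref{eq:spherical} and \eqref{eq:main} then gives, uniformly
in $\eps$,
\begin{equation}\label{eq:pairing}
  -\frac{2ik_\eps}R\int\zeta(|x|/R)\,u^\eps\Psi_b=\int f^\eps Z_R\Psi_b+O(R^{-c}).
\end{equation}
For fixed $R$ we have $\eps\int_0^\infty Z_Re^{(ik_\eps-i-\eps/2)r}dr\to1$ as $\eps\to0$. So
the integral on the right tends to $-2i\int h_-b$, and
$$
  \frac1R\int_0^\infty\zeta(r/R)e^{ir}r^{\frac{d-1}2}
  \int_{\Sp}u(r\theta)b(\theta)\,d\theta\,dr=\int_{\Sp}h_-b+O(R^{-c}).
$$
The left hand side is bilinear in $(\zeta,b)$ and bounded by
$\|u\|_\cM\|\zeta\|_2\|b\|_2$. By density we obtain \eqref{eq:weak} for $h_-$.

Testing the equation with $\overline{u^\eps}$ gives
$\|u^\eps\|_2^2=2\Real\int\psi^\eps\overline{u^\eps}$, that is,
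$$
  \|u^\eps-\psi^\eps\|_2=\|\psi^\eps\|_2=\eps^{-1/2}\|h_-\|_2.
$$
The function $\overline{u^\eps}$ solves \eqref{eq:NLHeps} with the source
$-2i\eps\,\overline{(u^\eps-\psi^\eps)}$, which thus has the same input power. Since
$\eps\|\Psi_b\|_2^2\to\|b\|_2^2$, the functionals
$b\mapsto\eps\int\overline{(u^\eps-\psi^\eps)}\Psi_b$ converge along a subsequence to
$b\mapsto\int\overline{h_+}\,b$ for some $h_+$ with $\|h_+\|_2\leq\|h_-\|_2$. Inserting the
factor $Z_R$ changes them by $O(\sqrt{\eps R})$. So \eqref{eq:pairing} for
$\overline{u^\eps}$ yields \eqref{eq:weak} for $h_+$.
\end{proof}

\section{Proof of Proposition~\ref{prop:rank}}\label{sec:rank}

We may assume $\|\mu\|_1=1$ and regard $\mu$ as a probability measure. Fix $s'\in(s,k)$ and
$\alpha\in(0,1)$ with $s'(1-\alpha)>s$, and put $\gamma:=\alpha\delta/(8d)$. Below we choose
a large integer $A$ and then a small $\delta'>0$, both independent of $h$. Let $n\geq1$ and
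$J$ be integers with $A^{-n}\leq\delta'$ and $A^{-J-1}<h\leq A^{-J}$.

For $y\in[0,1)^d$ consider the nested grids of cubes $y+A^{-j}(l+[0,1)^d)$, where
$l\in\Z^d$ and $j\geq0$. Let $Q^j(x)$ be the cube of generation $j$ that contains $x$. By
averaging over $y$ we find a choice of $y$ for which
\begin{equation}\label{eq:boundary}
  \sum_{j<J}\mu\big\{x:\dist(x,\partial Q^j(x))<\gamma A^{-j}\big\}\leq2d\gamma J.
\end{equation}
We disregard cubes of measure zero and set
$$
  S_Q:=\frac1{\mu(Q)}\int_QS,\qquad S_j(x):=S_{Q^j(x)}.
$$
Let $Q_i$ be the maximal grid cubes $Q$ for which $S_Q$ lies within distance $\delta$ of a
symmetric matrix of rank less than $k$. We have to estimate the measure of
$H':=H\setminus\bigcup Q_i$.

The $S_j$ form a martingale with $|S_j|\leq1$. Orthogonality of its increments gives
$\sum_j\|S_{j+n}-S_j\|_{L^2(\mu)}^2\leq n$. Call a cube $Q$ of generation $j$ \emph{good} if
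$$
  \int_Q|S_{j+n}-S_j|\,\mu+A^{-j}\int_Q|\diver S|\leq\delta'\mu(Q).
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:notgood}
  \sum_{j<J}\mu\{x:Q^j(x)\text{ is not good}\}
  \leq\frac{\sqrt{nJ}+2\|\diver S\|_1}{\delta'}.
\end{equation}

\medskip

\noindent\emph{Claim.} If $x\in H'$, the cube $Q=Q^j(x)$ is good and
$\dist(x,\partial Q)\geq\gamma A^{-j}$, then $\mu(Q^{j+1}(x))\leq A^{-s'}\mu(Q)$.

\medskip

To prove this we rescale so that $Q$ has side length one and $\mu(Q)=1$. Let $\varphi$ be a
test function supported in the interior of $Q$. In the identity
$\int S\nabla\varphi=-\int\varphi\diver S$ we replace $S$ first by $S_{j+n}\mu$ and then by
$S_Q\mu$. The first step costs at most $CA^{-n}\|\varphi\|_{C^2}$, because $S$ and
$S_{j+n}\mu$ have the same integral over each cube of generation $j+n$. As $Q$ is good, we
get
$$
  \Big|S_Q\int\nabla\varphi\,\mu\Big|\leq C\delta'\|\varphi\|_{C^2}.
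$$
Since $x\notin\bigcup Q_i$, at least $k$ eigenvalues of $S_Q$ have modulus larger than
$\delta/\sqrt d$. So there is a $k$-dimensional subspace $W$ with
$$
  \Big|\int v\cdot\nabla\varphi\,\mu\Big|\leq C\delta'\delta^{-1}|v|\,\|\varphi\|_{C^2}
  \quad\text{for all }v\in W.
$$
Choose $\varphi$ with $1_{Q^{j+1}(x)}\leq\varphi\leq1$, support in $B_{2\sqrt d/A}(x)$ and
$\|\varphi\|_{C^2}\leq CA^2$. For large $A$, its translates by $v\in W$ with
$|v|\leq\gamma/2$ are supported inside $Q$. Their integrals with respect to $\mu$ therefore
differ from that of $\varphi$ by at most $C\delta'\delta^{-1}A^2$. Among them there are at
least $c(\gamma A)^k$ with disjoint supports. Hence
$$
  \mu(Q^{j+1}(x))\leq C(\gamma A)^{-k}+C\delta'\delta^{-1}A^2\leq A^{-s'}
$$
if $A$ is large and then $\delta'$ is small. This proves the claim.

\medskip

For $x\in H'$ call $j<J$ exceptional if one of the two other hypotheses of the claim fails.
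If $x$ has at most $\alpha J$ exceptional indices, then
$\mu(Q^J(x))\leq A^{-s'(1-\alpha)J}\mu(Q^0(x))$. In each cube of generation zero, $H$ meets
at most $CA^{s(J+1)}$ cubes of generation $J$. The points with more than $\alpha J$
exceptional indices are controlled by \eqref{eq:boundary}, \eqref{eq:notgood} and Markov's
inequality. Altogether,
$$
  \mu(H')\leq CA^{s(J+1)-s'(1-\alpha)J}+\frac{2d\gamma}\alpha
  +\frac{\sqrt{nJ}+2\|\diver S\|_1}{\alpha\delta'J}.
$$
This is at most $\delta+\|\diver S\|_1$ if $J$ is large, that is, if $h$ is small. \qed

\section{Proof of Proposition~\ref{prop:pos}}\label{sec:pos}

Let $\mathcal P(r,\eta)$ denote the statement that $T_r\geq-(\eta E_r+r\phi_r)I$ holds at
every point of $\R^d$. By \eqref{eq:T}, $\mathcal P(r,C_0)$ is always true. We show that
$\eta$ can be improved by any fixed factor when passing from the scale $r^{1/10}$ to the
scale $r$.

\begin{lem}\label{lem:step}
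Let $\omega>0$ and let $r$ be sufficiently large, depending on $d,q,\omega$. Assume
$\int_{B_r(z)}E\leq r^{3/2}$ for all $z\in\R^d$, and let $(\log r)^{-3}\leq\eta\leq C_0$.
Then $\mathcal P(r^{1/10},\eta)$ implies $\mathcal P(r,\omega\eta)$.
\end{lem}

\begin{proof}
Put $\rho:=r^{1/10}$ and $\ell:=r^{39/40}$. Fix a point, which we take as the origin, and a
unit vector $v$. We write $[F]_Q:=\int_Qw_rF$ and $[F]:=[F]_{\R^d}$. By \eqref{eq:w},
\begin{equation}\label{eq:twoscales}
  |[T_\rho]-T_r(0)|\leq\frac{C\rho}rE_r(0),\qquad[E_\rho]\leq CE_r(0),\qquad
  [\phi_\rho]\leq C\phi_r(0).
\end{equation}
So we need a lower bound for $[T_\rho(v,v)]$.

\medskip

\noindent\emph{(A) The exceptional set.} Call a unit lattice cube bright if
$\int_QE>r^{-1/20}$, and let $H$ be the $r^{1/8}$-neighbourhood of the union of the bright
cubes. On all other cubes \eqref{eq:Sob} gives $\int_Qp\leq Cr^{-(q-2)/40}\int_QE$. The
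bright cubes contribute to $p_\rho$ outside $H$ only through the tail of $w_\rho$ beyond the
distance $r^{1/8}=r^{1/40}\rho$, which is exponentially small. Hence
$[p_\rho]_{\R^d\setminus H}\leq Cr^{-c}E_r(0)$, and \eqref{eq:moll} implies
\begin{equation}\label{eq:outside}
  [T_\rho(v,v)]_U\geq-Cr^{-c}E_r(0)-C\phi_r(0)
  \quad\text{for all measurable }U\subset\R^d\setminus H.
\end{equation}

\medskip

\noindent\emph{(B) Adapted coordinates.} Let $\Lambda$ be the symmetric matrix with
$\Lambda v=v$ and $\Lambda=\sqrt\eta\,I$ on $v^\perp$. Put $G:=\eta E_\rho+\rho\phi_\rho$.
By assumption $\Lambda(T_\rho+GI)\Lambda$ is positive semidefinite, so its norm is bounded
by its trace. Since $\eta|T_\rho|\leq C_0G$, there is a constant $C_1$, independent of
$\eta$, such that
$$
  |\Lambda T_\rho\Lambda|\leq\mu_0:=T_\rho(v,v)+C_1G.
$$
In the coordinates $y=\Lambda x/\ell$ define $S$ and $\mu$ by
$$
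  S(y)\,dy=w_r\,\Lambda T_\rho\Lambda\,dx,\qquad\mu(y)\,dy=w_r\,\mu_0\,dx.
$$
Then $(\diver_yS)\,dy=\ell\Lambda\diver_x(w_rT_\rho)\,dx$, so that
\begin{equation}\label{eq:divS}
  \|\diver S\|_1\leq C\ell\phi_r(0)+Cr^{-1/40}E_r(0).
\end{equation}
A unit ball in the $y$-variables corresponds to a subset of a ball of radius
$\ell(\log r)^{3/2}\leq r/2$ in the $x$-variables. By the growth assumption, it meets the
neighbourhoods of at most $r^{31/20}$ bright cubes. Each neighbourhood is mapped into a ball
of radius $h:=Cr^{1/8}/\ell=Cr^{-17/20}$, and $r^{31/20}\leq h^{-19/10}$ for large $r$.

Let $\delta\in(0,1)$. For large $r$, Proposition~\ref{prop:rank} thus applies with $k=2$ and
$s=\frac{19}{10}$. We denote by $Q_i$ the preimages of the resulting cubes in the
$x$-variables. Since $T_\rho(v,v)\geq-\mu_0$, we have
\begin{equation}\label{eq:remainder}
  [T_\rho(v,v)]_{H\setminus\bigcup Q_i}\geq-\delta[\mu_0]-\|\diver S\|_1.
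\end{equation}

\medskip

\noindent\emph{(C) The sign on $Q_i$.} We claim that for $Q=Q_i$
\begin{equation}\label{eq:sign}
  [T_\rho(v,v)]_Q\geq-C\delta[\mu_0]_Q-C\rho[\phi_\rho]_Q.
\end{equation}
The matrix $\Lambda[T_\rho]_Q\Lambda$ lies within distance $\delta[\mu_0]_Q$ of a symmetric
matrix of rank at most one, which is semidefinite. If it is positive semidefinite,
\eqref{eq:sign} follows at once. If it is negative semidefinite, then
$[T_\rho(v,v)]_Q\leq\delta[\mu_0]_Q$ and $\eta[T_\rho(v',v')]_Q\leq\delta[\mu_0]_Q$ for all
unit vectors $v'\perp v$. So $\eta[\tr T_\rho]_Q\leq C\delta[\mu_0]_Q$. Together with
$\tr T_\rho\geq\frac{c_0}2E_\rho-C\phi_\rho$ this gives
$[G]_Q\leq C\delta[\mu_0]_Q+C\rho[\phi_\rho]_Q$, and \eqref{eq:sign} follows from
$T_\rho(v,v)\geq-G$.

\medskip

We add \eqref{eq:outside} for the complement of $H\cup\bigcup Q_i$, \eqref{eq:remainder}
and all the inequalities \eqref{eq:sign}. Inserting \eqref{eq:divS} and the definition of
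$\mu_0$ we obtain
$$
  (1+C\delta)[T_\rho(v,v)]\geq-C(\delta\eta+r^{-c})E_r(0)-C\ell\phi_r(0),
$$
with constants independent of $\delta$ and $\eta$. We choose first $\delta$ small and then
$r$ large. In view of \eqref{eq:twoscales} and $\eta\geq(\log r)^{-3}$ we get
$T_r(0)(v,v)\geq-\omega\eta E_r(0)-r\phi_r(0)$.
\end{proof}

\noindent\textbf{Proof of Proposition~\ref{prop:pos}.} Let $\omega:=\tau/(100C_0)$ and
$\eta_r:=\tau(\log r_0/\log r)^2$. For $r_0\leq r<r_0^{10}$, Lemma~\ref{lem:step} with
$\eta=C_0$ gives $\mathcal P(r,\tau/100)$ and hence $\mathcal P(r,\eta_r)$. For
$r\geq r_0^{10}$ and $\rho=r^{1/10}$ we have $\eta_\rho=100\eta_r$, and
$(\log r)^{-3}\leq\eta_\rho\leq1$ if $r_0$ is large. So $\mathcal P(\rho,\eta_\rho)$ implies
$\mathcal P(r,\eta_r)$ by the same lemma. Induction over the intervals
$[r_0^{10^n},r_0^{10^{n+1}})$ finishes the proof. \qed

\section{Proof of Theorem~\ref{thm:rad}}\label{sec:rad}

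In this section $d\geq3$ and $\frac{2(d+1)}{d-1}\leq q<\frac{2d}{d-2}$. We first collect
some estimates for $\cR:=(-\Delta-1-i0)^{-1}$. Let $\Omega_0:=B_1$,
$\Omega_j:=B_{2^j}\setminus B_{2^{j-1}}$ and
$$
  \|F\|_\cB:=\sum_j2^{j/2}\|F\|_{L^2(\Omega_j)},\qquad
  \|v\|_{\cB^*}:=\sup_j2^{-j/2}\|v\|_{L^2(\Omega_j)}.
$$
We use two known facts. The first is that
\begin{equation}\label{eq:KRS}
  \cR:\cB+L^{q'}\to\cB^*\cap L^q\quad\text{is bounded},
\end{equation}
see \cite{AH,KRS,Gu} and \cite[Theorem~1.1]{IS}. For the second, let $\mathcal A$ be the
closed subspace of those functions in $\cB^*$ that have an expansion \eqref{eq:strong} on
all of $\R^d$ for some $h_\pm\in L^2(\Sp)$. Then every solution of $\Delta v+v=0$ in $\cB^*$
is a Herglotz wave, and it belongs to $\mathcal A$ together with its derivatives \cite{AH}.

Let $\nabla_\perp$ denote the angular part of the gradient. Let $\cZ$ be the space of all
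$F_1+F_2+\diver Y$ with $F_1\in\cB$, $F_2\in L^{q'}$ and $|x|^{1/2}Y\in L^2$, where $Y$
vanishes on $B_1$ and $x\cdot Y=0$. It carries the natural norm of a sum of spaces.

\begin{lem}\label{lem:linear}
We have
\begin{align}
  \|\cR F\|_q+\|\cR F\|_{\cB^*}+\|\nabla\cR F\|_{\cB^*}&\leq C\|F\|_\cZ,\label{eq:lin1}\\
  \|\cR F\|_q&\leq C\Big(\sum_j\|F\|_{L^{q'}(\Omega_j)}^q\Big)^{1/q}
  \quad\text{for }F\in L^{q'}.\label{eq:lin2}
\end{align}
\end{lem}

\begin{proof}
Since $\cZ\subset H^{-1}$, the gradient term in \eqref{eq:lin1} is controlled by the second
term and Caccioppoli's inequality. By \eqref{eq:KRS} and duality it then suffices to show
$$
  \int_{|x|\geq1}\frac{|\nabla_\perp\cR\psi|^2}{|x|}\leq C\|\psi\|_{\cB+L^{q'}}^2
$$
for Schwartz functions $\psi$. We split $\psi$ by a smooth frequency cutoff. For the part
with frequencies $|\xi|\geq2$ we use that $\cR$ acts boundedly from $H^{-1}$ to $H^1$ there.
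For the part with frequencies $|\xi|\leq3$, \eqref{eq:KRS} bounds both $v=\cR\psi$ and
$\nabla v$ in $\cB^*\cap L^q$. We test the divergence of the stress tensor of $v$, with
$\Gamma=0$, against $\chi(x/L)\nabla\jb x$ and let $L\to\infty$. This gives the required
bound
$$
  \int\frac{|\nabla_\perp v|^2}{\jb x}
  \leq C\|v\|_{\cB^*}^2+C\|\nabla v\|_{\cB^*}^2+C\int|\psi|(|v|+|\nabla v|).
$$

Estimate \eqref{eq:lin2} follows from Young's inequality for sequences once we know
$$
  \|1_{\Omega_j}\cR1_{\Omega_k}\|_{L^{q'}\to L^q}\leq C2^{-|j-k|/q}.
$$
By \eqref{eq:KRS} and symmetry we may assume $j\geq k+3$. The relevant part of the
convolution kernel is then a sum of boundedly many terms
$2^{-j(d-1)/2}e^{i|x|}b(2^{-j}x)$. Here $b$ is bounded in $C^\infty$ and, after a rotation,
supported in $\{x_1\geq c,\ |x|\leq C\}$. For fixed $x_1$, the Fourier transform of such a
term in the other $d-1$ variables is bounded, by stationary phase. By interpolation,
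convolution in these variables maps $L^{q'}$ to $L^q$ with norm at most
$C2^{-j(d-1)(1/2-1/q)}\leq C2^{-2j/q}$. H\"older's inequality in the first variable
contributes the factor $C2^{j/q}2^{k/q}$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:rad}.} The function $u$ is bounded and solves
\eqref{eq:NLH}, so $\phi=0$ and $\int_{B_r(z)}E\leq Cr$ for $r\geq1$. By elliptic
regularity, $\nabla u$ is bounded and $\nabla^2u\in\cB^*$. Proposition~\ref{prop:mono} and
\eqref{eq:compare} apply with a fixed $r_0$, and the right hand side of \eqref{eq:compare}
is $O((\log R)^{-2})$. Constants may now depend on $\|u\|_\cM$. Those that multiply a power
of the small parameter $\delta$ introduced below do not depend on $\delta$.

\medskip

\noindent\emph{(A) The stress tensor at infinity.} Put $\tr_\perp T:=\tr T-T(\hat x,\hat x)$
and $\chi_j:=\chi(2^{-j}\cdot)-\chi(2^{1-j}\cdot)$. For smooth $a$ on $\R^d\setminus\{0\}$,
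homogeneous of degree one, $\diver T=0$ gives
$$
  \int\chi_jT:\nabla^2a=I_j(a)-I_{j-1}(a),\qquad
  I_j(a):=-\int T\big(\nabla a,\nabla[\chi(2^{-j}\cdot)]\big).
$$
The numbers $I_j(a)$ are bounded. Taking $a=|x|$ and using \eqref{eq:compare} we obtain
\begin{equation}\label{eq:summable}
  \sum_{j\geq j_0}\int\frac{\chi_j}{|x|}\tr_\perp T^{(2^j)}<\infty,
\end{equation}
where all terms are nonnegative. For general $a$ we have $(\nabla^2a)x=0$, so
$|T^{(2^j)}:\nabla^2a|\leq C|x|^{-1}\tr_\perp T^{(2^j)}$. Hence $I_j(a)$ converges.

The measures $2^{j(d-1)}T(2^jx)\,dx$ are locally bounded. By \eqref{eq:compare} and
\eqref{eq:summable}, each of their weak limits on $\R^d\setminus\{0\}$ is positive
semidefinite and has $\tr_\perp=0$. Being divergence-free, it has the form
$\theta\otimes\theta\,dr\,d\nu(\theta)$ in polar coordinates, with a finite measure
$\nu\geq0$ on $\Sp$. Since $\int a\,d\nu=\lim I_j(a)$, the limit is unique. It is invariant
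under the rescaling, so it is also the limit of $R^{d-1}T(Rx)\,dx$ as $R\to\infty$. By
\eqref{eq:trace} and $D=\frac12\Delta m$,
\begin{equation}\label{eq:blowdown}
  \text{every weak limit of }R^{d-1}E(Rx)\,dx\text{ is bounded by }c_0^{-1}\,dr\,d\nu.
\end{equation}

For small $\delta>0$ let $\Sigma:=\{\theta:\nu(\{\theta\})\geq\delta^2\}$, which is a finite
set. Fix $\theta_0\notin\Sigma$, off the equator if $\Gamma_+\neq\Gamma_-$. By compactness
it suffices to prove the theorem for some open cone around $\theta_0$. Choose a closed cap
$U$ around $\theta_0$ such that $\nu(U)<\delta^2$ and $\Gamma$ is constant on the cone
over~$U$. If $\vartheta>0$ is small, then \eqref{eq:blowdown} gives
$\Theta(z,\vartheta|z|)\leq C\delta^2$ for all $z$ in a truncated cone
$$
  \cC_0:=\{x:|x|>R_0,\ |\hat x-\theta_0|<\vartheta\}
$$
with directions in $U$. Every ball $B_r(z)\subset\cC_0$ satisfies $r\leq\vartheta|z|$. So
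Proposition~\ref{prop:mono} implies
\begin{equation}\label{eq:smallMorrey}
  \int_{B_r(z)}E\leq C\delta^2r\quad\text{whenever }r\geq1,\ B_r(z)\subset\cC_0.
\end{equation}

\medskip

\noindent\emph{(B) Smallness in $L^q$ on dyadic pieces.} Let $0\leq\varphi\leq1$ be a test
function whose support has diameter at most $L$, where $L\geq1$. From
$\varphi u=\cR(-\Delta-1)(\varphi u)$ and a translate of \eqref{eq:KRS} we get
\begin{equation}\label{eq:local}
  \|\varphi u\|_q\leq CL^{1/2}\|2\nabla\varphi\cdot\nabla u+u\Delta\varphi\|_2
  +C\|u\|_{L^q(\supp\varphi)}^{q-1}.
\end{equation}
Let $M(r)$ be the supremum of $\|u\|_{L^q(B_r(z))}$ over all $z$ with
$B_{4r}(z)\subset\cC_0$. By \eqref{eq:smallMorrey} and Sobolev's inequality,
$M(r)\leq C\delta$ for $1\leq r\leq4$. For $r\geq4$ we cover $B_{2r}(z)$ by boundedly many
balls of radius $r/4$ centered in it. Then \eqref{eq:local} gives
$M(r)\leq C\delta+CM(r/4)^{q-1}$. If $\delta$ is small, induction yields
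$M(r)\leq C\delta$ for all $r\geq1$. The same argument applies to $u^*$.

In particular, the integrals of $p$ over the dyadic pieces of a smaller cone are bounded.
We multiply the identity
$$
  |\nabla_\perp u|^2+|\nabla_\perp u^*|^2=\tr_\perp T+(d-1)\big(\tfrac14\Delta m+\kappa p\big)
$$
by $\chi_jb(\hat x)/|x|$, where $b$ is an angular cutoff, integrate and sum over $j$. By
\eqref{eq:compare} and \eqref{eq:summable} we obtain
\begin{equation}\label{eq:angular}
  \int_{\{|x|>1,\ |\hat x-\theta_0|<\vartheta/4\}}\frac{|\nabla_\perp u|^2}{|x|}<\infty.
\end{equation}

Next we pass from balls to long thin sectors. With $\vartheta':=\vartheta/100$ let
$$
  S_n(R):=\big\{|\hat x-\theta_0|<2^{-n}\vartheta',\ \big||x|-R\big|<2^n\vartheta'R\big\},
  \qquad M_n:=\limsup_{R\to\infty}\|u\|_{L^q(S_n(R))}.
$$
We know $M_0\leq C\delta$. Let $2^{n+2}\vartheta'\leq\frac12$. In \eqref{eq:local} we take a
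product of an angular and a radial cutoff that equals one on $S_{n+1}(R)$ and is supported
where $|\hat x-\theta_0|<2^{-n}\vartheta'$ and $||x|-R|<2^{n+2}\vartheta'R$. Then
$L\leq C2^n\vartheta'R$, and the support is covered by a universal number of sets $S_n(R')$
with $R'\geq R/2$. As $R\to\infty$, the radial derivative of the cutoff contributes at most
$C\delta+o(1)$ by \eqref{eq:blowdown}. Its angular derivative contributes $o(1)$ by
\eqref{eq:angular}, and its Laplacian contributes $O(1/R)$. So
$M_{n+1}\leq C\delta+CM_n^{q-1}$. By induction $M_n\leq C\delta$ for some $n$ with
$2^n\vartheta'>\frac18$. Hence there is a truncated open cone $\cC_1$ around $\theta_0$,
contained in the domain of integration in \eqref{eq:angular}, such that
\begin{equation}\label{eq:smallLq}
  \|u\|_{L^q(\cC_1\cap\Omega_j)}\leq C\delta\quad\text{for all }j.
\end{equation}

\medskip

\noindent\emph{(C) Integrability and asymptotics.} Fix $l\in\{1,\dots,d\}$. Let $a$ be
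smooth and supported in $\cC_1$, with $a(x)=x_lb(\hat x)$ for large $|x|$, where $b=1$ near
$\theta_0$. The function
$$
  v:=\nabla a\cdot\nabla u+\tfrac12(\Delta a)u
$$
satisfies $v,\nabla v\in\cB^*$ and coincides with $\partial_lu$ on a smaller truncated cone.
As $\Gamma$ is constant on $\cC_1$, a computation gives
\begin{equation}\label{eq:v}
  (-\Delta-1)v=N'(u)v+F,\qquad
  F:=\tfrac{2-q}2(\Delta a)N(u)-2\diver(\nabla^2a\nabla u)-\tfrac12(\Delta^2a)u.
\end{equation}
Here $N'(u)$ is the real derivative, so $|N'(u)v|\leq C|u|^{q-2}|v|$. We have $F\in\cZ$.
Indeed, the first term lies in $L^{q'}$ by \eqref{eq:smallLq} and the last one lies
in $\cB$. For large $|x|$ the field $\nabla^2a\nabla u$ is orthogonal to $x$ and bounded by
$C|\nabla_\perp u|/|x|$, so \eqref{eq:angular} takes care of the middle term.

The functions $v_R:=\chi(\cdot/R)v$ satisfy $(-\Delta-1)v_R=N'(u)v_R+F_R$ with $F_R$ bounded
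in $\cZ$. Here we use $v,\nabla v\in\cB^*$ and the fact that a radial cutoff commutes with
the divergence of a tangential field. Lemma~\ref{lem:linear}, H\"older's inequality and
\eqref{eq:smallLq} imply
$$
  \|v_R\|_q\leq C\|F_R\|_\cZ+C\delta^{q-2}\|v_R\|_q.
$$
For small $\delta$ we conclude $v\in L^q$. As $l$ was arbitrary, $\nabla u$ is
$q$-integrable on a cone around $\theta_0$. Testing \eqref{eq:NLH} with
$\chi(\cdot-z)^q|u|^{q-2}\bar u$ and using $\Gamma\geq0$ and Young's inequality gives
$\int_{B_1(z)}|u|^q\leq C\int_{B_2(z)}|\nabla u|^q$. So $u\in L^q(\cC_2)$ for a truncated
open cone $\cC_2\subset\cC_1$ around $\theta_0$.

We now repeat the construction with $a$ supported in $\cC_2$. Then the whole right hand side
$\tilde F$ of \eqref{eq:v} lies in $\cZ$, and $v-\cR\tilde F$ is a Herglotz wave. Compactly
supported elements are dense in $\cZ$, and by the asymptotics of the fundamental solution
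$\cR$ and $\nabla\cR$ map them into $\mathcal A$. So \eqref{eq:lin1} shows
$\partial_lv\in\mathcal A$. Summing over $l$, we see that $\Delta u$ agrees with an element
of $\mathcal A$ on a truncated cone around $\theta_0$. Since $u=-\Delta u-N(u)$ and
$N(u)\in L^2(\cC_2)$, the function $u$ has an expansion of the form \eqref{eq:strong} on
that cone. By \eqref{eq:weak}, its coefficients are $h_-$ and $h_+$. \qed

\end{document}
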